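# Existence of steady gravity waves over a bottom of finite height at low Froude numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** The problem treated here is the steady flow of water over an obstacle of arbitrary height at small Froude number. The classical expansion in powers of the Froude number contains no waves at any order, and the waves that do appear have been described by formal asymptotics and by computation. It is proved that the full free-boundary problem has a solution which is uniform upstream and tends downstream to a Stokes wave of exponentially small amplitude. The solution is first built from a core, a cut-off Stokes wave and a decaying remainder, with algebraic bounds only. Bernoulli's condition is then continued into the fluid as an ordinary differential equation. For a vertical step this yields the asymptotic formula for the amplitude, with a constant that is shown to be nonzero. For a rectangular obstacle, reversibility reduces the absence of waves to one real equation for a phase, which gives exactly drag-free flows at a sequence of Froude numbers tending to zero.

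## 1. Introduction

We consider the steady, two-dimensional, irrotational flow of an ideal fluid over an uneven bottom. The fluid has a free surface, gravity $g$ acts on it, and surface tension is neglected. The depth $H$ and the speed $U$ far upstream are taken as units, and
$$\varepsilon=U^2/(gH)$$
is the square of the Froude number. Write $z=x+iy$, where $y=0$ is the upstream level of the surface. The bottom is a simple piecewise smooth curve in $\{y<0\}$ that coincides with $y=-1$ far to the left and with $y=-d$ far to the right, where $d>0$. Neither its height nor its slope is assumed small.

Let $w=\phi+i\psi$ be the complex potential and $\Pi=\{-1<\psi<0\}$. A *steady flow* is a conformal map $z(w)$ of $\Pi$, continuous on $\overline\Pi$, that takes $\psi=-1$ onto the bottom and satisfies Bernoulli's condition
$$\frac{\varepsilon}{2|z'|^2}+\operatorname{Im}z=\frac\varepsilon2\qquad\text{on }\psi=0. \tag{1.1}$$
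The complex velocity is $W=1/z'$. A *Stokes wave* is a steady flow over the flat bottom $y=-d$ for which $z'$ is periodic. Its amplitude $a$ is that of the first harmonic of the surface height as a function of $\phi$, and $a=0$ is allowed. The wave resistance problem asks for a steady flow with no waves upstream.

For subcritical streams, the existence theorems known to us perturb a uniform flow. They include the work of Nalimov [16] on small bottom irregularities, the spatial dynamics of Mielke [15] and Kirchgässner [12], and the theorem of Pagani and Pierotti [18] for slender bodies. They do not apply to an obstacle of fixed size as $\varepsilon\to0$.

In that limit the surface flattens, and the flow can be expanded in powers of $\varepsilon$ about the flow under a rigid lid. Ogilvie [17] pointed out that no term of the expansion contains a wave. This is the low-speed paradox. The divergence of such series was studied in [23]. Chapman and Vanden-Broeck [5] explained the waves by formal exponential asymptotics and predicted their size for a step; see also [14, 22], and [11] for computations. Forbes [8] found numerically that the waves behind a symmetric obstacle can disappear at special parameter values, and further evidence is given in [10, 14].

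To our knowledge, none of the three expected facts has been proved for obstacles of finite size at low Froude numbers: that the flow exists, that its waves have the predicted size, and that they can vanish exactly. We prove all three.

Let $Z(\zeta)$ be a conformal map of $\Pi$ onto the region between the bottom and the lid $y=0$ that preserves the two ends. Put
$$S(\zeta)=\int_0^\zeta Z'(t)^3\,dt .$$
This function maps the real axis onto itself. Let $\Sigma>0$ be the supremum of those $\sigma$ for which its inverse $\zeta(s)$ continues holomorphically to $-\sigma\le\operatorname{Im}s\le0$ with $|\operatorname{Im}\zeta|<1$.

**Theorem 1.1.** *For every bottom as above there is $\varepsilon_0>0$ with the following property. For $0<\varepsilon\le\varepsilon_0$ there are a steady flow $z$, depending continuously on $\varepsilon$, and a Stokes wave $z_{\rm St}$ such that*
$$z'-1=O(e^{\phi/2})\quad(\phi\to-\infty),\qquad z'-z_{\rm St}'=O(e^{-\phi/2})\quad(\phi\to+\infty).$$
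*The flow agrees with the low-speed expansion to every order, and it is locally unique in the sense of Lemma 4.2. For each $\sigma<\Sigma$, the amplitude of $z_{\rm St}$ satisfies $a(\varepsilon)=O(e^{-\sigma/\varepsilon})$ as $\varepsilon\to0$.*

**Theorem 1.2.** *Let the bottom be a single vertical step from depth $1$ to depth $d\ne1$. Then, as $\varepsilon\to0$,*
$$a(\varepsilon)=\big(C(d)+o(1)\big)\,\varepsilon^{-1/5}\exp\Big(-\frac{\min(1,d^3)}{\varepsilon}\Big),$$
*where*
$$C(d)=|\Lambda|\Big(\frac{2|1-d^2|}{5\pi d^2}\Big)^{6/5}\times\begin{cases}d^4e^{3(1-d^2)/2},&d<1,\\ d,&d>1,\end{cases}$$
*and $\Lambda\neq0$ is the absolute constant of Lemma 6.2. In particular, this flow has waves for all small $\varepsilon$.*

**Theorem 1.3.** *Let the bottom be $y=-1$ with a rectangular obstacle of any length and any height less than $1$. There are constants $\ell>0$ and $\vartheta\in\mathbb R$, and numbers $\varepsilon_j\to0$ with*
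$$\ell/\varepsilon_j=j\pi+\vartheta+o(1)\qquad(j\to\infty),$$
*such that for $\varepsilon=\varepsilon_j$ the flow is symmetric about the center of the obstacle. It then has no waves at either end and exerts no drag. Conversely, $\operatorname{dist}(\ell/\varepsilon-\vartheta,\pi\mathbb Z)\to0$ along every sequence $\varepsilon\to0$ on which $a(\varepsilon)=0$.*

**Remark 1.4.** The number $\ell$ is the integral of $W_0^{-2}\,dx$ over half of the top of the obstacle, where $W_0=1/Z'$ is the rigid-lid velocity. Only local uniqueness is asserted. The surface-piercing hulls of [22] are not covered.

We now compare the proof with earlier work. Its plan comes from the paper of Deng and Sun [7] on the diatomic Fermi–Pasta–Ulam–Tsingou lattice. They write a wave as a core, plus a cut-off exact periodic solution, plus a decaying remainder. They solve for the remainder while the ripples are only algebraically small, and they use reversibility to reduce the last matching condition to a scalar equation for a phase. The decomposition itself goes back to Beale [4], Sun [20], and Amick and Toland [2].

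Two things change here. The obstacle is of order one and the short wavelength varies along the surface, so we replace the center manifold reduction by a weighted estimate. Also, the phase is not free, because upstream waves are forbidden. It is the Froude number that turns the phase, and to use this we must find the exponentially small wave.

For that purpose we use the differential equation by which Lewy [13] proved the analyticity of the free surface. The function $S$ and the corner equation appear formally in [5]. Rigorous results beyond all orders for other problems are found in [1, 3, 9, 21, 24]. Our sign argument for $\Lambda\ne0$ is in the spirit of [1, 21], and [3] also obtains a sequence of localized solutions from an oscillating splitting function.

The paper is organized as follows. Section 2 reduces the problem to one equation on the surface and constructs the core and the Stokes waves. Section 3 solves the linear problem with no upstream waves, and Section 4 produces the flow by a fixed point argument. In Section 5 Bernoulli's condition is continued into the fluid, which completes the proof of Theorem 1.1. Section 6 analyzes a corner and proves Theorem 1.2. Section 7 uses reversibility to prove Theorem 1.3. The Appendix proves two lemmas of Section 6.

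The letters $M$ and $c$ stand for large and small positive constants independent of $\varepsilon$, and $\varepsilon$ is always taken sufficiently small. We write $B\preceq C$ if $|B|\le M\varepsilon^{-n_0}|C|$, where the exponent $n_0$ does not depend on the order $N$ of the approximation introduced below.

## 2. Formulation as an equation on the surface

Put $d_-=1$ and $d_+=d$. By reflection, $Z$ is conformal on $|\operatorname{Im}\zeta|<1$, and $Z'>0$ on the real axis. Near each end of $\Pi$, the bounded harmonic function $\operatorname{Im}(Z-d_\pm\zeta)$ vanishes on both sides of the strip. Hence $Z$ continues across the bottom there, and
$$Z'(\zeta)=d_\pm+O(e^{-\pi|\operatorname{Re}\zeta|})\qquad(\operatorname{Re}\zeta\to\pm\infty,\ |\operatorname{Im}\zeta|\le2). \tag{2.1}$$
For a symmetric bottom we normalize $Z$ by $Z(-\bar\zeta)=-\overline{Z(\zeta)}$.

For a real function $\eta(\phi)$, let $\chi=\chi[\eta]$ be the holomorphic function on $\Pi$, of growth at most $e^{|\phi|}$, that is real on $\psi=-1$, vanishes at $w=-i$, and has imaginary part $\eta$ on $\psi=0$. It extends by reflection to $-2<\psi<0$. On the surface,
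$$\chi'=\mathcal K\eta+i\eta',$$
where $\mathcal K$ is the Fourier multiplier with symbol $K(k)=k\coth k$.

The symbol is holomorphic for $|\operatorname{Im}k|<\pi$. So $\mathcal K$ has order one in Sobolev spaces with exponential weights of rate less than $\pi$, and it loses at most two derivatives in the corresponding supremum norms. Note that $\operatorname{Re}\chi$ may grow linearly in $\phi$.

We look for
$$z(w)=Z(w+\chi(w)). \tag{2.2}$$
If $\sup|\chi'|\le1/10$, this map is conformal and takes $\psi=-1$ onto the given bottom. Condition (1.1) becomes
$$\mathcal B[\eta]:=\operatorname{Im}Z(\phi+\chi)+\frac\varepsilon2\Big(|Z'(\phi+\chi)|^{-2}|1+\chi'|^{-2}-1\Big)=0. \tag{2.3}$$
The uniform stream downstream has depth $h=d(1+\eta_\infty)$, where
$$h-d=\frac\varepsilon2(1-h^{-2}),\qquad h=d+\frac\varepsilon2(1-d^{-2})+O(\varepsilon^2). \tag{2.4}$$

Fix a smooth cutoff $\xi$ with $\xi=0$ for $\phi\le1$ and $\xi=1$ for $\phi\ge2$. We write $f=O_{\mathcal A}(\delta)$ if $f$ is smooth, has limits $f_\pm=O(\delta)$ at $\pm\infty$, and $f-f_\pm$ and each of its derivatives are $O(\delta e^{-2|\phi|})$ on $\pm\phi\ge0$. The first lemma gives the low-speed expansion.

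**Lemma 2.1.** *For each $N\ge2$ there is a function*
$$\eta_N=\varepsilon\,\frac{Z'^2-1}{2Z'^3}+O_{\mathcal A}(\varepsilon^2),$$
*continuous in $\varepsilon$, with limits $0$ at $-\infty$ and $\eta_\infty$ at $+\infty$. The residual $\mathcal B[\eta_N]$ is $O_{\mathcal A}(\varepsilon^{N+1})$ and has zero limits. Moreover $\eta_{N'}-\eta_N=O_{\mathcal A}(\varepsilon^{N+1})$ for $N'>N$. If the bottom is symmetric, $\eta_N$ is even.*

**Proof.** Starting from $0$, iterate the map $\eta\mapsto\eta-\mathcal B[\eta]/Z'(\phi)$. The derivative of the first term of (2.3) in the direction $\tilde\eta$ is
$$\operatorname{Re}Z'(\phi+\chi)\,\tilde\eta+\operatorname{Im}Z'(\phi+\chi)\operatorname{Re}\chi[\tilde\eta].$$
Let $\eta=O_{\mathcal A}(\varepsilon)$. By (2.1), $Z'(\phi+\chi)-Z'(\phi)$ and its derivatives are $O(\varepsilon e^{-5|\phi|/2})$, which absorbs the linear growth of $\operatorname{Re}\chi[\tilde\eta]$. The second term of (2.3) carries the factor $\varepsilon$. Thus the derivative of the iteration map sends $O_{\mathcal A}(\delta)$ to $O_{\mathcal A}(\varepsilon\delta)$, and the $N$th iterate has residual $O_{\mathcal A}(\varepsilon^{N+1})$.

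The limits of the iterates follow the same iteration for the uniform streams. They are therefore $0$ and $\eta_\infty+O(\varepsilon^{N+1})$. Adding a multiple of $\xi$ of size $O(\varepsilon^{N+1})$ makes the second limit exact. For a symmetric bottom $d=1$, no correction is needed, and the iteration preserves evenness. ∎

Put $\chi_N=\chi[\eta_N]$, $z_N=Z(w+\chi_N)$ and $\mathcal B_N=\mathcal B[\eta_N]$. Since $1+\chi_N'$ is real on the bottom, we may write
$$\chi=\chi_N+(1+\chi_N')\,\omega,\qquad\omega=\chi[v],\qquad p=\operatorname{Re}\omega|_{\psi=0}. \tag{2.5}$$
This is a version of Plotnikov's transformation [19]. To first order, $z$ changes by $z_N'\omega$, and $\mathcal B$ changes by
$$\operatorname{Im}(z_N'\omega)-\varepsilon|z_N'|^{-2}\operatorname{Re}\big(\omega'+\omega z_N''/z_N'\big).$$
The coefficient of $p$ in this expression is $\mathcal B_N'$. Hence (2.3) is equivalent to
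$$\mathcal Lv+|z_N'|^2(\mathcal B_N+\mathcal B_N'p)+Q[v]=0, \tag{2.6}$$
where
$$\mathcal L=A-\varepsilon\mathcal K,\qquad A=|z_N'|^2\operatorname{Re}z_N'+\varepsilon\operatorname{Im}(z_N''/z_N')=Z'^3+O_{\mathcal A}(\varepsilon).$$
The limits of $A$ are $1$ and $h^3$.

The remainder $Q[v]$ is a smooth function of $(\phi,p,v,\mathcal Kv,v')$ for $|p|\le c(1+|\phi|)$ and $|v|+|\mathcal Kv|+|v'|\le c$. It vanishes to second order when the last four arguments vanish. By (2.1) and Lemma 2.1,
$$Q=Q_\infty+O(e^{-3|\phi|/2}),\qquad Q_\infty[v]=\frac\varepsilon2\Big(\frac1{(1+\mathcal Kv)^2+v'^2}-1\Big)+\varepsilon\mathcal Kv, \tag{2.7}$$
and the same estimate holds for all derivatives of $Q-Q_\infty$.

Put $\mathcal L_+=h^3-\varepsilon\mathcal K$. A periodic solution of
$$\mathcal L_+v+Q_\infty[v]=0 \tag{2.8}$$
gives the Stokes wave $z_{\rm St}=h(w+\chi[v])+i(h-d)$. Let $k_0=h^3/\varepsilon+O(e^{-c/\varepsilon})$ be the positive root of $\varepsilon K(k)=h^3$, and put $e_\alpha=\operatorname{Re}(\alpha e^{ik_0\phi})$.

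**Lemma 2.2.** *For $\alpha\in\mathbb C$ with $|\alpha|\le c\varepsilon$, equation (2.8) has a periodic solution $v_\alpha$ with wave number $k_\alpha$ and first harmonic $\operatorname{Re}(\alpha e^{ik_\alpha\phi})$. It depends continuously on $(\alpha,\varepsilon)$, locally uniformly in $\phi$, and*
$$k_\alpha-k_0\preceq|\alpha|,\qquad\big\|v_\alpha-\operatorname{Re}(\alpha e^{ik_\alpha\phi})\big\|_{C^6}\preceq|\alpha|^2 .$$
*The amplitude of the corresponding Stokes wave is $a=h|\alpha|$.*

**Proof.** We use the usual bifurcation from a simple eigenvalue [6], and only have to check that it is uniform in $\varepsilon$. Set $v=\varepsilon u(\lambda\phi/\varepsilon)$, with $u$ even and $2\pi$-periodic. After division by $\varepsilon$, (2.8) is a smooth equation from $H^8$ to $H^7$, with bounds independent of $\varepsilon$.

The linear part multiplies the $n$th mode by $h^3-\varepsilon K(n\lambda/\varepsilon)$. At $\lambda=\varepsilon k_0$, this factor has modulus at least $c(1+n)$ for $n\neq1$. For $n=1$ it vanishes, and its $\lambda$-derivative is $-1+o(1)$. Put $u=t(\cos+\tilde u)$, with $\tilde u$ orthogonal to $\cos$, and divide the equation by $t$. The implicit function theorem gives $\tilde u=O(t)$ and $\lambda-\varepsilon k_0=O(t)$, uniformly in $\varepsilon$. Take $t=|\alpha|/\varepsilon$ and translate. ∎

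## 3. The linear problem with no upstream waves

In this section $\|\cdot\|$ is the $L^2$ norm.

**Lemma 3.1.** *For $\nu=\pm1/2$ and $j=0,1,2$, the operator $\mathcal L_\nu=e^{-\nu\phi}\mathcal Le^{\nu\phi}$ maps $H^{j+1}$ bijectively onto $H^j$. Its inverse has norm at most $M\varepsilon^{-j-2}$.*

**Proof.** The operator is $A$ minus the multiplier $\varepsilon K(k-i\nu)$, and
$$K(k-i\nu)=|k|-i\nu\operatorname{sgn}k+O(e^{-|k|}).$$
Let $A\ge c_0>0$ and put $k_1=c_0/(10\varepsilon)$. Let $\Theta$ be a smooth multiplier in the variable $\varepsilon k$, equal to $1$ for $|k|\le2k_1$ and to $0$ for $|k|\ge3k_1$.

Suppose that $\mathcal L_\nu u=f$. Since $A$ is Lipschitz, $[A,\Theta]$ has norm $O(\varepsilon)$. Also $\operatorname{Re}\langle\mathcal L_\nu\Theta u,\Theta u\rangle\ge\frac12c_0\|\Theta u\|^2$. Hence
$$\|\Theta u\|\le M(\|f\|+\varepsilon\|u\|). \tag{3.1}$$

Let $u_\pm$ be the part of $u$ with frequencies $\pm k>k_1$. As $A$ is real,
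$$\operatorname{Im}\langle f,u_+\rangle=\varepsilon(\nu+o(1))\|u_+\|^2+\operatorname{Im}\langle A(u-u_+),u_+\rangle .$$
By mollification, $A=A_1+A_2$, where $A_1$ is bounded with spectrum in $|k|\le k_1$ and $\sup|A_2|\le M\varepsilon^2$. Only frequencies of $u$ in $[0,2k_1]$ contribute to $\langle A_1(u-u_+),u_+\rangle$. Therefore
$$\varepsilon\|u_+\|^2\le M\big(\|f\|\|u\|+\|\Theta u\|^2+\varepsilon^2\|u\|^2\big).$$
The same holds for $u_-$. Together with (3.1), this gives $\|u\|\le M\varepsilon^{-1}\|f\|$.

The bounds on derivatives follow from the equation, each at the cost of a factor $\varepsilon^{-1}$. The adjoint of $\mathcal L_\nu$ is $\mathcal L_{-\nu}$, which satisfies the same estimate. So $\mathcal L_\nu$ is onto. ∎

Let $E^j$ be the real Hilbert space with norm $\|\cosh(\phi/2)f\|_{H^j}$.

**Lemma 3.2.** *The map $\mathcal T(\alpha,r)=\mathcal L(\xi e_\alpha+r)$ is a bijection from $\mathbb C\times E^3$ onto $E^2$, and $\|\mathcal T^{-1}\|\preceq1$.*

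**Proof.** We have
$$\mathcal L\xi-\xi\mathcal L_+=(A-h^3)\xi-\varepsilon[\mathcal K,\xi]. \tag{3.2}$$
This operator maps functions whose $C^6$ norm grows at most linearly boundedly into $E^2$. Since $\mathcal L_+e_\alpha=0$, it follows that $\mathcal T$ maps into $E^2$. It is injective by Lemma 3.1.

Given $f\in E^2$, Lemma 3.1 provides $v$ with $\mathcal Lv=f$ and $e^{-\phi/2}v\in H^3$. Then $\mathcal L_+v=f_1$, where $f_1=f-(A-h^3)v$ and $\|f_1\|_{E^2}\preceq\|f\|_{E^2}$. Thus
$$v(\phi)=\frac1{2\pi}\int_{\operatorname{Im}k=-1/2}\frac{\hat f_1(k)\,e^{ik\phi}}{h^3-\varepsilon K(k)}\,dk .$$
In $|\operatorname{Im}k|\le1/2$ the denominator has only the simple zeros $\pm k_0$, where its derivative has modulus about $\varepsilon$. On the edges of this strip its modulus is at least $c\varepsilon^2(1+|k|)$.

Moving the contour to $\operatorname{Im}k=1/2$ gives $v=e_\alpha+\tilde v$, with $|\alpha|+\|e^{\phi/2}\tilde v\|_{H^3}\preceq\|f\|_{E^2}$. Take $r=\xi\tilde v+(1-\xi)v$. ∎

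## 4. Existence of the flow

We seek a solution of (2.6) in the form
$$v=\xi v_\alpha+r,\qquad(\alpha,r)\in\mathbb C\times E^3. \tag{4.1}$$
Write the left side of (2.6) as $\mathcal T(\alpha,r)+\mathcal M(\alpha,r)$, and put $\mu=|\alpha|+\|r\|_{E^3}$.

**Lemma 4.1.** *There is $n_0$, independent of $N$, such that $\|\mathcal T^{-1}\|\le M\varepsilon^{-n_0}$ and, for $\mu\le\varepsilon^{n_0+1}$,*
$$\|\mathcal M(\alpha,r)\|_{E^2}\le M\varepsilon^N+M\varepsilon^{-n_0}\mu^2 .$$

**Proof.** By (2.8) and $\mathcal L_+e_\alpha=0$,
$$\mathcal M=(\mathcal L\xi-\xi\mathcal L_+)(v_\alpha-e_\alpha)+|z_N'|^2(\mathcal B_N+\mathcal B_N'p)+(Q-Q_\infty)[v]+\big(Q_\infty[v]-\xi Q_\infty[v_\alpha]\big).$$
Lemma 2.2 gives $\partial^j(v_\alpha-e_\alpha)\preceq|\alpha|^2(1+|\phi|)$ for $j\le6$. By (3.2), the first term is $\preceq\mu^2$ in $E^2$.

Next, $p\preceq\mu(1+|\phi|)$, and
$$(v,\mathcal Kv,v')=\xi\,(v_\alpha,\mathcal Kv_\alpha,v_\alpha')+\varrho,\qquad\|\varrho\|_{E^2}\preceq\mu .$$
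So the second term is $O(\varepsilon^N)$ by Lemma 2.1, and the third is $\preceq\mu^2$ by (2.7). In the last term the purely periodic parts cancel for $\phi\ge2$. Since $Q_\infty$ vanishes to second order and $H^2$ is an algebra, that term is also $\preceq\mu^2$. ∎

Take $N\ge3n_0+5$. By Lemma 4.1, $-\mathcal T^{-1}\mathcal M$ maps the closed convex set $\{\mu\le\varepsilon^{N-n_0-1}\}$ into itself. This set is compact and metrizable in the weak topology.

If $(\alpha_j,r_j)$ converges weakly, then the corresponding functions $p,v,\mathcal Kv,v'$ converge locally uniformly. The sequence $\mathcal M(\alpha_j,r_j)$ is bounded in $E^2$, so it converges weakly to the value of $\mathcal M$ at the limit. The map is thus weakly continuous, and the Schauder–Tychonoff theorem gives a fixed point. Formulas (4.1), (2.5) and (2.2) turn it into a steady flow.

**Lemma 4.2.** *Equation (2.3) has at most one solution with $\sup_\Pi|\chi'-\chi_2'|\le\varepsilon^{5/2}$ and $e^{-\phi/2}\eta\in H^1$.*

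**Proof.** Use (2.5) with $N=2$. Such a solution has $|v|+|\omega'|\le M\varepsilon^{5/2}$, $|p|\le M\varepsilon^{5/2}(1+|\phi|)$ and $e^{-\phi/2}v\in H^1$. Let $\tilde v,\tilde p$ be the differences for two solutions. By (2.6) and (2.7),
$$|\mathcal L\tilde v|\le M\varepsilon^{5/2}\big(|\tilde v|+|\mathcal K\tilde v|+|\tilde v'|+e^{-|\phi|}|\tilde p|\big).$$
Since $\tilde p'=\mathcal K\tilde v$ and $\chi[\tilde v](-i)=0$, we have $|\tilde p|\le M(1+e^{\phi/2})\|e^{-\phi/2}\tilde v\|_{H^1}$. Lemma 3.1 now gives
$$\|e^{-\phi/2}\tilde v\|_{H^1}\le M\varepsilon^{1/2}\|e^{-\phi/2}\tilde v\|_{H^1}.$$
So $\tilde v=0$. ∎

The solutions constructed above lie in this class, so they do not depend on $N$. If $\varepsilon_j\to\varepsilon>0$, every weak limit of the corresponding solutions also lies in the class. Hence $\chi$ and $\chi'$ depend continuously on $\varepsilon$, locally uniformly in $\overline\Pi$.

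For any $n$ we may take $N$ so large that
$$|\alpha|\le M\varepsilon^n,\qquad|\chi'-\chi_N'|+|\chi''-\chi_N''|\le M\varepsilon^n\min(1,e^{\phi/2})\quad\text{in }\overline\Pi. \tag{4.2}$$
On the surface this follows from (4.1), and inside from the Phragmén–Lindelöf principle in $-2\le\psi\le0$. In the same way, $\omega'-\chi[v_\alpha]'=O(e^{-\phi/2})$ as $\phi\to+\infty$. With (2.1), this proves all of Theorem 1.1 except the exponential bound. From now on we use (4.2) with $n=20$.

## 5. Continuation into the fluid and smallness of the waves

On the surface let $P=|W|^2=1-2\varepsilon^{-1}\operatorname{Im}z$. Differentiating, and using $\overline{z'}=W/P$, we obtain Lewy's equation
$$\varepsilon\frac{dP}{dw}=i\Big(\frac1W-\frac WP\Big). \tag{5.1}$$
Its coefficients are holomorphic in the fluid. We use the independent variable
$$s=s_1+is_2=S(w+\chi(w)),$$
in which the surface is a graph within $O(\varepsilon)$ of the real axis. For $V=P/W^2$, equation (5.1) becomes
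$$\varepsilon V_s=i\gamma\Big(1-\frac1V\Big)+2\varepsilon bV,\qquad\gamma=(1+\chi')^2,\qquad b=-(\log W)_s. \tag{5.2}$$
Note that $\gamma\,ds=W^{-3}dw$.

Fix $0<\sigma<\Sigma$. Between the line $s_2=-\sigma$ and the surface, (2.1), Lemma 2.1 and (4.2) give
$$|\gamma-1|\le M\varepsilon,\qquad|\operatorname{Im}\gamma|\le M\varepsilon m,\qquad|b|\le Mm, \tag{5.3}$$
where
$$m(s)=e^{-c|s_1|}+\varepsilon^4\,\mathbf 1_{\{s_1>0\}}.$$
For $s_1\le0$ we also have $|\gamma-1|\le M\varepsilon m$. The integral of $m$ over $s_1\le\varepsilon^{-3}$ is bounded.

We treat two situations together.

- In the *regular case*, $\rho\equiv1$, and (5.3) holds in discs of radius $c$ about the points considered.
- In the *corner case* of Section 6, $\rho=\min(1,|s-s_c|)$ for a fixed point $s_c$. The coefficients are holomorphic in discs of radius $c\rho$ and satisfy (5.3), except that near $s_c$ the bound on $b$ is replaced by $|b|\le1/(3|s-s_c|)$.

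Define $V_0=1$ and
$$V_{j+1}^{-1}=1+\frac{i\varepsilon}\gamma\big(\partial_sV_j-2bV_j\big),\qquad V_*=V_{10}. \tag{5.4}$$
Suppose that $\rho\ge T\varepsilon$, with $T$ large. By induction, Cauchy's estimates give $V_{j+1}-V_j=O(m(\varepsilon/\rho)^{j+1})$. Hence
$$V_*=1+2i\varepsilon b/\gamma+O(m\varepsilon^2/\rho^2). \tag{5.5}$$
Moreover, $V_*$ satisfies (5.2) up to the residual $i\gamma(V_{10}^{-1}-V_{11}^{-1})=O(m(\varepsilon/\rho)^{11})$.

**Lemma 5.1.** *Fix $T$ large. Let $I$ be an oriented horizontal ray or segment in $\{s_1\le\varepsilon^{-3}\}$ along which $\rho$ is nonincreasing and at least $T\varepsilon$.*

1. *If $I$ comes from $s_1=-\infty$, then (5.2) has a unique solution with $V-1=O(e^{cs_1})$ at $-\infty$. It exists on all of $I$, and $|V-V_*|\le M(\varepsilon/\rho)^{10}\min(1,e^{cs_1})$.*
2. *Suppose that $I$ has length $O(\varepsilon^{-3})$ and starts at a point where $\rho\ge c$ and $V-V_*=O(\varepsilon^{10})$. Then the solution exists on $I$, and $|V-V_*|\le M(\varepsilon/\rho)^{10}$.*

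**Proof.** The function $u=V-V_*$ satisfies
$$u_s=\Big(\frac{i\gamma}{\varepsilon VV_*}+2b\Big)u+O\big(m\varepsilon^{10}\rho^{-11}\big).$$
By (5.5), the coefficient of $u$ is
$$i\gamma/\varepsilon+6b+O(m\varepsilon/\rho^2)+O(|u|/\varepsilon).$$
Assume provisionally that $\int|u|\,|ds|\le\varepsilon$. Consider the real part of the coefficient between an earlier point $s'$ and a later point $s$ of $I$. By (5.3) and the bound on $b$ near $s_c$, the integral of its absolute value is at most $M+2\log(\rho(s')/\rho(s))$. For zero initial data, Gronwall's inequality gives
$$|u(s)|\le M\int\Big(\frac{\rho(s')}{\rho(s)}\Big)^2\frac{m(s')\,\varepsilon^{10}}{\rho(s')^{11}}\,|ds'|\le M\Big(\frac\varepsilon{\rho(s)}\Big)^{10}.$$
In (1) the integral has the extra factor $\min(1,e^{cs_1})$. In (2) the initial value adds $M\varepsilon^{10}\rho^{-2}$. In both cases $\int|u|\,|ds|\le M\varepsilon(T^{-9}+\varepsilon^6)$, which closes the argument for large $T$.

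For (1), start with $u=0$ at a point that tends to $-\infty$, and pass to the limit. The difference of two solutions as in (1) satisfies a linear homogeneous equation whose coefficient is $i/\varepsilon$ plus a function integrable at $-\infty$. A solution of such an equation that tends to $0$ vanishes identically. ∎

The upward direction is stable. On a vertical line, as long as $|V-1|\le1/10$, equation (5.2) gives
$$\varepsilon\frac d{ds_2}|V-1|\le-\frac12|V-1|+M\varepsilon|b|. \tag{5.6}$$
Where $V_*$ is defined, it also gives
$$\varepsilon\frac d{ds_2}|V-V_*|\le-\frac12|V-V_*|+M(\varepsilon/\rho)^{11}. \tag{5.7}$$

**Lemma 5.2.** *For each $\sigma<\Sigma$, the surface values of $V$ extend holomorphically to the part of $\{s_2\ge-\sigma,\ s_1\le\varepsilon^{-3}\}$ below the surface. There $|V-1|\le M\varepsilon m$.*

**Proof.** Apply Lemma 5.1(1) on the line $s_2=-\sigma$, and continue the solution upward by (5.6). This gives a holomorphic solution with the stated bound that is $C^1$ up to the surface. Along the surface, both it and $\overline W/W$ solve (5.2) and tend exponentially to $1$ upstream. The uniqueness argument of Lemma 5.1 shows that they coincide. ∎

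To read off the amplitude, put $R=\varepsilon^{-2}$ and
$$J=\int_{R-1/\varepsilon}^{R+1/\varepsilon}\big(P-h^{-2}\big)\,e^{-ik_\alpha(w-R)-(w-R)^2}\,dw .$$
On this interval, $P-h^{-2}=-2hv_\alpha/\varepsilon+O(e^{-c/\varepsilon^2})$. The Gaussian selects one Fourier mode of $v_\alpha$, and the others contribute $O(e^{-c/\varepsilon^2})$. Thus
$$|J|=\sqrt\pi\,a/\varepsilon+O(e^{-c/\varepsilon^2}). \tag{5.8}$$

Now move the contour down to $s_2=-\sigma$. The vertical sides contribute $O(e^{-c/\varepsilon^2})$. In this region $s_2=d^3\psi+O(\varepsilon)$, and $k_\alpha=d^3/\varepsilon+O(1)$. Hence $|e^{-ik_\alpha(w-R)}|\le Me^{-\sigma/\varepsilon}$ on the new contour, where $P$ is bounded by Lemma 5.2. It follows that $a\le Me^{-\sigma/\varepsilon}$, and Theorem 1.1 is proved.

## 6. Waves generated by a corner

Let the bottom be a step or a rectangle, and call its highest horizontal piece the *plateau*. Let $\zeta_c$ correspond to the end of the plateau, taking the upstream end for the rectangle. Put $s_c=S(\zeta_c)$.

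**Lemma 6.1.** *On the plateau, $\operatorname{Im}S=-\Sigma$. For the step, $\Sigma=\min(1,d^3)$. For the rectangle, $s_c=-\ell-i\Sigma$, with $\ell>0$ as in Remark 1.4. The function $\zeta(s)$ continues holomorphically across the line $s_2=-\Sigma$, except at the images of the ends of the plateau. Near $s_c$, $\zeta-\zeta_c$ is a holomorphic function of $(s-s_c)^{2/5}$ with a simple zero.*

The proof is in Section 8.1.

Put $X=\varepsilon^{-3}$ for the step and $X=\ell/2$ for the rectangle. Recall that $Z'^3=1/\zeta'(s)$ and that $\chi$ is holomorphic across the bottom. Hence, near $s_c$,
$$b=\frac1{5(s-s_c)}+O\big(|s-s_c|^{-3/5}\big), \tag{6.1}$$
and the limit
$$\kappa=\lim_{s\to s_c}Z'^{-6}\Big(\frac{s-s_c}i\Big)^{6/5}$$
exists and is nonzero. In the region $-\Sigma\le s_2\le-\Sigma/2$, $s_1\le X$, we are therefore in the corner case of Section 5.

Set $s=s_c+i\varepsilon\tau$. As $\varepsilon\to0$, equation (5.2) tends, locally uniformly in $\tau$, to
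$$\mathcal V'=-1+\frac1{\mathcal V}+\frac2{5\tau}\mathcal V. \tag{6.2}$$
The function $V_*$ tends to the corresponding iterate $\mathcal V_*=1+\frac2{5\tau}+O(\tau^{-2})$, a rational function with real coefficients.

**Lemma 6.2.** *Let $\mathcal V_\pm$ solve (6.2) in the quadrants $\{\operatorname{Re}\tau\ge T,\ \pm\operatorname{Im}\tau\ge0\}$, with $\mathcal V_\pm-\mathcal V_*=O(|\tau|^{-10})$. These conditions determine $\mathcal V_\pm$ uniquely, and the limit*
$$\Lambda=\lim_{t\to+\infty}t^{-6/5}e^t\big(\mathcal V_+(t)-\mathcal V_-(t)\big)$$
*exists and is not zero.*

The proof is in Section 8.2. The existence of $\mathcal V_\pm$ is shown in the next proof. Put
$$\sigma_\varepsilon=\Sigma-6\varepsilon\log(1/\varepsilon).$$

**Lemma 6.3.** *The function $V$ extends holomorphically to the part of $\{s_2\ge-\sigma_\varepsilon,\ s_1\le X\}$ below the surface, with $|V-1|\le1/10$. Uniformly for $s_2=-\sigma_\varepsilon$ and $\operatorname{Re}s_c+c\le s_1\le X$, we have $V=V_*+D+O(\varepsilon^{10})$, where*
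$$D=\big(\Lambda\kappa+o(1)\big)\,\varepsilon^{-6/5}W^{-6}\exp\Big(\frac i\varepsilon\int_{s_c}^s\gamma\,ds\Big) \tag{6.3}$$
*and $c\varepsilon^{24/5}\le|D|\le M\varepsilon^{24/5}$.*

**Proof.** *Step 1: two solutions.* Consider the levels $-\Sigma+T\varepsilon\le s_2\le-\Sigma/2$. Apply Lemma 5.1(1) on the lowest level, for $s_1\le\operatorname{Re}s_c$, and continue upward by (5.6). As in Lemma 5.2, the result is the continuation $V$ of the surface values. On each level it is the solution of Lemma 5.1(1). So $|V-V_*|\le M(\varepsilon/\rho)^{10}$ for $s_1\le\operatorname{Re}s_c$.

Next, define a solution $\tilde V$ by $\tilde V=V_*$ at the point $X+i(-\Sigma+T\varepsilon)$. Continue it up the line $s_1=X$ by (5.7), and then to the left on each level by Lemma 5.1(2). Thus $|\tilde V-V_*|\le M(\varepsilon/\rho)^{10}$ for $\operatorname{Re}s_c\le s_1\le X$.

*Step 2: the limit at the corner.* As functions of $\tau$, the solutions $V$ and $\tilde V$ are bounded and equicontinuous on compact subsets of the two quadrants in Lemma 6.2. Their limit points satisfy the hypotheses of that lemma. Hence $V\to\mathcal V_+$ and $\tilde V\to\mathcal V_-$.

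*Step 3: transport of the difference.* Let $D=V-\tilde V$ and
$$\mathcal E=\varepsilon^{6/5}W^6D\exp\Big(-\frac i\varepsilon\int_{s_c}^s\gamma\,ds\Big).$$
By Step 2, for each fixed $t\ge T$,
$$\mathcal E(s_c+i\varepsilon t)\to\kappa\,t^{-6/5}e^t\big(\mathcal V_+(t)-\mathcal V_-(t)\big). \tag{6.4}$$
Equation (5.2) gives $D_s=\big(i\gamma/(\varepsilon V\tilde V)+2b\big)D$. By (5.5), the terms containing $b$ cancel in the equation for $\mathcal E$. We obtain $\mathcal E_s=\beta\mathcal E$, with
$$|\beta|\le Mm\varepsilon/\rho^2+M\varepsilon^{-1}\big(|V-V_*|+|\tilde V-V_*|\big).$$

Integrate upward from $s_c+i\varepsilon t$ to the level $-\sigma_\varepsilon$, and then to the right. On the vertical part, $\int|\beta|\,|ds|\le M/t$. On the horizontal part, $|V-V_*|\le|D|+|\tilde V-V_*|$. So, as long as $|D|\le\varepsilon^{9/2}$,
$$\int|\beta|\,|ds|\le M/\log(1/\varepsilon)+M\varepsilon^{1/2},$$
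and $\mathcal E$ stays bounded.

On this level $W^{-1}$ is bounded, and by (5.3) the modulus of $\exp(i\varepsilon^{-1}\int_{s_c}^s\gamma)$ is comparable to $\varepsilon^6$. Hence $|D|\le M\varepsilon^{24/5}$. The provisional bound therefore persists, and $V$ continues up to $s_1=X$.

Letting $\varepsilon\to0$ and then $t\to\infty$ in (6.4) gives (6.3). The lower bound follows from $\Lambda\kappa\ne0$. Finally, (5.6) continues $V$ from this level up to the surface. ∎

**Proof of Theorem 1.2.** Move the contour of $J$ to the level $s_2=-\sigma_\varepsilon$. In the region of integration, (4.2) gives
$$W=h^{-1}+O(\varepsilon^{20}),\qquad V_*=1+O(\varepsilon^{10}),\qquad k_\alpha=h^3/\varepsilon+O(\varepsilon^{10}).$$
(For the last estimate, take $n$ larger in the bound on $\alpha$.) Let $w_c$ be the corner in the $w$-plane and put $I_c=\int_{w_c}^RW^{-3}dw$. Lemma 6.3 shows that, on the new contour,
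$$P-h^{-2}=\big(\Lambda\kappa+o(1)\big)\,h^4\varepsilon^{-6/5}e^{iI_c/\varepsilon}e^{ik_\alpha(w-R)}.$$
Comparison with (5.8) gives
$$a=(1+o(1))\,|\Lambda\kappa|\,d^4\varepsilon^{-1/5}e^{-\operatorname{Im}I_c/\varepsilon}. \tag{6.5}$$

The velocity $W$ is real on the plateau. If $d<1$, integrate along the plateau to $R-i$ and then upward. By (2.4),
$$\operatorname{Im}I_c=h^3+O(\varepsilon^{20})=d^3+\tfrac32\varepsilon(d^2-1)+O(\varepsilon^2).$$

If $d>1$, integrate along the plateau to $\phi=-\infty$, then upward, and then along the surface to $R$. On the surface write $W=qe^{-i\theta}$. Condition (1.1) gives $\sin\theta=-\varepsilon q^2q'$, so
$$\operatorname{Im}I_c=1+\int_{-\infty}^Rq^{-3}\sin3\theta\,d\phi=1+3\varepsilon\log h+O(\varepsilon^3).$$

Substituting these values and formula (8.2) for $|\kappa|$ into (6.5) proves the theorem. ∎

## 7. Waveless flows over a rectangle

Now $d=h=1$ and the bottom is symmetric, so the problem is reversible. The mirror image of our flow is given by
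$$\chi^*(w)=-\overline{\chi(-\bar w)},\qquad W^*(w)=\overline{W(-\bar w)},\qquad P^*(w)=\overline{P(-\bar w)}.$$
It solves (2.3) and (5.1).

Let $w_*$ be the point of the imaginary axis at which $s_2=-\sigma_\varepsilon$. Since $\chi_N$ is symmetric, (4.2) shows that $s_1=O(\varepsilon^{20})$ on this axis. So $P$ is defined on the segment from $0$ to $w_*$ by Lemma 6.3. Put
$$\Gamma(\varepsilon)=\operatorname{Im}P(w_*).$$
This function is continuous, because $P(w_*)$ is obtained by integrating (5.1) from $w=0$ and the flow depends continuously on $\varepsilon$. The next lemma reduces the matching of the two halves of the flow to one real equation.

**Lemma 7.1.** *The conditions $\Gamma(\varepsilon)=0$, $\chi=\chi^*$ and $a(\varepsilon)=0$ are equivalent.*

**Proof.** If $\chi=\chi^*$, the flow tends to the uniform stream at both ends, so $a=0$. If $a=0$, then $\chi^*$ also satisfies the hypotheses of Lemma 4.2, so $\chi=\chi^*$. This identity implies $P=P^*$ and hence $\Gamma=0$.

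Suppose now that $\Gamma=0$. For functions on the surface put
$$\|f\|_\star=\sup_\phi e^{-|\phi|/2}\|f\|_{C^{1/2}[\phi,\phi+1]},\qquad\Delta=\|\chi-\chi^*\|_\star<\infty .$$
The maximum principle, the local Hölder estimate for conjugate functions and the normalization at $w=-i$ give
$$\Delta\le M\|\eta-\eta^*\|_\star . \tag{7.1}$$
By Cauchy's estimate, $|W-W^*|\le M\Delta e^{|\phi|/2}$ at points whose distance from the surface and from the corners is bounded below. The difference $Y=P-P^*$ satisfies
$$\varepsilon Y'=\frac{iW}{PP^*}\,Y+i\Big(\frac1W-\frac1{W^*}-\frac{W-W^*}{P^*}\Big),\qquad Y(w_*)=0. \tag{7.2}$$

We first show that $P$ is holomorphic in a whole strip $-c<\psi<0$, with
$$V-1=O(\varepsilon e^{-c|\phi|}+\varepsilon^5).$$
For $\phi\le\varepsilon^{-2}$ this is Lemma 5.2. For $\phi\ge\varepsilon^{-2}$, Theorem 1.1 and (4.1) give $|W-1|\le e^{-c/\varepsilon}$. Integrating (5.1) downward amplifies this by at most $e^{M|\psi|/\varepsilon}$, which is harmless in a thin strip of fixed width.

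Use $\varsigma=S(w)$ as the coordinate in this strip, and fix a small $\delta>0$. On the imaginary axis, $W/(PP^*)$ has real part at least $c$. Integrating (7.2) upward from $w_*$ therefore gives $|Y|\le M\Delta$ at $\varsigma=-i\delta$.

In a fixed neighborhood of the line $\operatorname{Im}\varsigma=-\delta$, equation (7.2) has the form
$$\varepsilon Y_\varsigma=i\lambda Y+f,\qquad\lambda=1+O(\varepsilon e^{-c|\varsigma|}+\varepsilon^5),\qquad|f|\le M\Delta e^{|\varsigma|/2},$$
with $\lambda$ and $f$ holomorphic. Here we used $\operatorname{Re}\varsigma=\phi+O(1)$. The function $\tilde Y=Y+f/(i\lambda)$ satisfies
$$\tilde Y_\varsigma=\frac{i\lambda}\varepsilon\tilde Y+\Big(\frac f{i\lambda}\Big)_\varsigma .$$
Cauchy's estimate and Gronwall's inequality give $|Y|\le M\Delta e^{|\varsigma|/2}$ on the whole line.

The function $Y$ is bounded and is real on the surface, so it extends by reflection to $|\operatorname{Im}\varsigma|\le\delta$. Applying the Phragmén–Lindelöf principle to $Y/\cosh(\varsigma/2)$, and then Cauchy's estimate, we obtain $\|Y\|_\star\le M\Delta$.

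Finally, on the surface,
$$-\frac\varepsilon2Y=\operatorname{Im}\big(G\,(\chi-\chi^*)\big),\qquad G=\int_0^1Z'\big(\phi+\chi^*+t(\chi-\chi^*)\big)\,dt .$$
Here $G$ is bounded in $C^1$, $\operatorname{Re}G\ge c$, and $\operatorname{Im}G=O(\varepsilon)$ in $C^1$. Hence $\|\eta-\eta^*\|_\star\le M\varepsilon\Delta$. By (7.1), $\Delta=0$. ∎

**Proof of Theorem 1.3.** In the variable $w$, the iteration (5.4) reads
$$V_{j+1}^{-1}=1+i\varepsilon W^3\big(V_j'+2V_jW'/W\big).$$
It commutes with the reflection $f(w)\mapsto\overline{f(-\bar w)}$. Since $W-W^*=O(\varepsilon^{20})$ in a fixed neighborhood of $w_*$, we get $\operatorname{Im}(W^2V_*)(w_*)=O(\varepsilon^{10})$.

At $w_*$ we have
$$s-s_c=\ell+6i\varepsilon\log(1/\varepsilon)+O(\varepsilon^{20}),\qquad W\to1/Z'(-i)>0.$$
By Lemma 2.1 and (4.2), $(\gamma-1)/\varepsilon$ converges uniformly on the path of integration in (6.3). Lemma 6.3 therefore gives
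$$W^2D=(C_0+o(1))\,\varepsilon^{24/5}e^{i\ell/\varepsilon}\qquad\text{at }w_*,$$
with a constant $C_0\ne0$. Writing $C_0=|C_0|e^{-i\vartheta}$, we obtain
$$\Gamma(\varepsilon)=|C_0|\,\varepsilon^{24/5}\big(\sin(\ell/\varepsilon-\vartheta)+o(1)\big).$$

So $\Gamma$ has a zero $\varepsilon_j$ with $\ell/\varepsilon_j=j\pi+\vartheta+o(1)$ for every large $j$, and all its small zeros have this form. By Lemma 7.1, these zeros are exactly the values at which the flow is symmetric and $a=0$. In a symmetric flow the pressure forces on the two vertical faces cancel, so the drag is zero. ∎

## 8. Appendix

### 8.1. Proof of Lemma 6.1

With a suitable normalization, the Schwarz–Christoffel formula gives
$$Z'^2=\frac{1+e^{\pi\zeta}}{1+d^{-2}e^{\pi\zeta}}\quad\text{(step)},\qquad Z'^2=\frac{\cosh\pi\zeta+\beta_1}{\cosh\pi\zeta+\beta_2}\quad\text{(rectangle)}, \tag{8.1}$$
where $1<\beta_1<\beta_2$. On $\operatorname{Im}\zeta=-1$, the zeros correspond to the ends of the plateau and the poles to the feet of the vertical faces. The function $S$ is continuous on $\overline\Pi$ except at the poles. It tends to $\infty$ there and at both ends of the strip.

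On each horizontal piece of the bottom $Z'>0$, so $\operatorname{Im}S$ is constant and $\operatorname{Re}S$ increases. By (2.1), $-\operatorname{Im}S=d_\pm^3$ on the two unbounded pieces. On the top of the rectangle,
$$-\operatorname{Im}S=\int_0^1Z'(-it)^3\,dt<1,$$
because $0<Z'<1$ on the imaginary axis. In every case the plateau carries the smallest value, which we call $\Sigma_0$. The formula for $\ell$ follows from $ds=Z'^2dz$.For real $s_1$, let $\zeta(s_1-it)$ solve $d\zeta/dt=-iZ'^{-3}$ with initial value $S^{-1}(s_1)$. Along this trajectory $S=s_1-it$. So it cannot return to the real axis, and it cannot approach a pole or infinity in finite time. On a vertical face $Z'$ is imaginary. The vector field is then holomorphic near the open face and tangent to it, so the trajectory cannot reach it.

The trajectory therefore stays in $\Pi$ until it meets a closed horizontal piece. This happens at a time at least $\Sigma_0$, with equality only for the plateau. In particular, $\zeta(s)$ is holomorphic for $-\Sigma_0<s_2\le0$.

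Let $\mathcal J$ be the image of the open plateau under $\operatorname{Re}S$. If $s_1\notin\overline{\mathcal J}$, the trajectory is still in $\Pi$ at time $\Sigma_0$. Consider the set of $s_1\in\mathcal J$ whose trajectory meets the plateau at time $\Sigma_0$.

- It is open, because the field is holomorphic near the open plateau and transversal to it.
- Its complement in $\mathcal J$ is open, by continuous dependence.
- It is not empty. It contains $0$ for the rectangle, and all points of $\mathcal J$ of large modulus for the step.

Hence this set is all of $\mathcal J$. It follows that $\Sigma=\Sigma_0$, and that $\zeta(s)$ continues across $s_2=-\Sigma$ except at the ends of $\mathcal J$.

Since $Z'^2$ has a simple zero at $\zeta_c$, the difference $S(\zeta)-s_c$ is $(\zeta-\zeta_c)^{5/2}$ times a nonvanishing holomorphic function. One branch of the inverse agrees with $\zeta(s)$ on $\mathcal J-i\Sigma$, and hence in a half-disc above $s_c$. This proves the last assertion. ∎

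### 8.2. Proof of Lemma 6.2 and the constant $\kappa$

The difference $\mathcal D$ of two solutions of (6.2), each of the form $1+\frac2{5\tau}+O(\tau^{-2})$, satisfies
$$\mathcal D'=\Big(-1+\frac6{5\tau}+O(\tau^{-2})\Big)\mathcal D .$$
On a vertical ray, a nonzero solution of this equation has modulus comparable to $|\tau|^{6/5}$. This proves uniqueness, and uniqueness gives $\mathcal V_-(\tau)=\overline{\mathcal V_+(\bar\tau)}$. On the real axis, the same equation shows that the limit $\Lambda$ exists, and that it vanishes only if $\mathcal V_+=\mathcal V_-$ there.

Suppose that this happens. Then $\mathcal V_\pm$ join to one holomorphic solution $\mathcal V=1+\frac2{5\tau}+O(\tau^{-2})$ in the half-plane $\operatorname{Re}\tau>T$, and $\mathcal V$ is real on the real axis. By the Laplace inversion formula,
$$\mathcal V(\tau)-1=\int_0^\infty e^{-\tau t}F(t)\,dt,$$
where $F$ is real, continuous and exponentially bounded, with $F(0)=2/5$.

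By (6.2), $1-1/\mathcal V=\frac2{5\tau}\mathcal V-\mathcal V'$. This is the Laplace transform of
$$F_1(t)=tF(t)+\frac25\Big(1+\int_0^tF\Big).$$
The identity $\mathcal V-1=(1-1/\mathcal V)+(1-1/\mathcal V)(\mathcal V-1)$ gives $F=F_1+F_1*F$. That is,
$$(1-t)F(t)=\frac25\Big(1+\int_0^tF\Big)+\int_0^tF_1(t-t')F(t')\,dt'.$$
Let $t_0$ be the first positive zero of $(1-t)F(t)$, so that $0<t_0\le1$. Both $F$ and $F_1$ are positive on $[0,t_0)$. At $t_0$ the left side is $0$, while the right side is at least $2/5$. This contradiction proves that $\Lambda\ne0$. ∎

For the step, $\zeta_c=-i$, and (8.1) gives $|Z'|^2\sim B|\zeta-\zeta_c|$ with $B=\pi d^2/|1-d^2|$. Hence $|s-s_c|\sim\frac25B^{3/2}|\zeta-\zeta_c|^{5/2}$, and
$$|\kappa|=\Big(\frac2{5B}\Big)^{6/5}=\Big(\frac{2|1-d^2|}{5\pi d^2}\Big)^{6/5}. \tag{8.2}$$
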